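\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,amsmath,mathtools,enumitem}
\setlist[enumerate]{font=\textup}
\usepackage[hidelinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introqst}[introthm]{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{nota}{Notation}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Finf}{\mathbb F_\infty}
\newcommand{\acts}{\curvearrowright}
\newcommand{\inv}{^{-1}}
\newcommand{\sub}{\preccurlyeq}
\newcommand{\alg}[1]{\mathbf{#1}}
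\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}

\title[Non-amenable groups with dynamical comparison]{Non-amenable groups whose minimal actions have dynamical comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every minimal action of $\SL_n(\Z)$, $n\geq3$, on the Cantor space has dynamical comparison, and likewise for all arithmetic groups of $\Q$-rank at least two. The action need not be free or amenable. For free minimal actions we obtain comparison for many more groups, among them all irreducible non-uniform lattices of higher rank, products of two non-torsion groups, groups with an infinite amenable normal subgroup, and Thompson's groups. The method transports comparison from one amenable subgroup to the whole group. For free actions of an arbitrary finitely generated group, we show that the failure of comparison is bounded, up to cancellation, by the cost of the Bernoulli shift minus one.
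\end{abstract}

\maketitle

\section{Introduction}

Let a countable group $G$ act minimally on the Cantor space $X$. A clopen set $U$ is \emph{dynamically subequivalent} to a clopen set $V$, in symbols $U\sub V$, when $U$ can be cut into finitely many clopen pieces that group elements carry to disjoint subsets of $V$. Invariant probability measures obstruct this, and the action has \emph{dynamical comparison} when they are essentially the only obstruction: $U\sub V$ holds as soon as $V$ is nonempty and $\mu(U)<\mu(V)$ for all such measures $\mu$. If there are none, the condition says that every nonempty clopen set is paradoxical.

The property goes back to Glasner and Weiss \cite{GW}, who proved it for minimal homeomorphisms. It became central to the classification of crossed products through the work of Kerr \cite{Kerr} and Kerr--Szab\'o \cite{KS}. Downarowicz and Zhang \cite{DZ} established it for groups of subexponential growth, and Glasner and Liu \cite{GL} recently did so for all amenable groups. For non-amenable groups, the general results so far concern topologically amenable actions. After the work of Gardella, Geffen, Kranz and Naryshkin \cite{GGKN}, comparison was proved for all minimal amenable Cantor actions by Liu, Ma and Wu \cite{LMW}, and for the free ones independently by Elek and Tim\'ar \cite{ET}. These theorems do not reach any measure-preserving action of a non-amenable group.

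Melleray \cite[Question 6.1]{Mel} asked whether all minimal Cantor actions have comparison. Boldrini and Prasad \cite{BP} showed that they do not, by constructing topologically free counterexamples for $\Finf$, with and without invariant measures. His question therefore has to be asked one group at a time.

\begin{introqst}\label{qst}
For which countable groups does every minimal action on the Cantor space have dynamical comparison? For which does every free minimal action have it?
\end{introqst}

The results above are consistent with the answer ``exactly the amenable ones''. To our knowledge, no non-amenable group was known to have either property. Our first theorem provides non-amenable groups with the stronger one.

\begin{introthm}\label{thm:arithmetic}
Let $\alg G$ be a connected almost $\Q$-simple algebraic group of $\Q$-rank at least two, and let $\Gamma\leq\alg G(\Q)$ be an arithmetic subgroup. Then every minimal action of $\Gamma$ on the Cantor space has dynamical comparison. In particular, this holds for $\SL_n(\Z)$ with $n\geq3$, for $\Sp_{2n}(\Z)$ with $n\geq2$, and for their subgroups of finite index.
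\end{introthm}

These groups have property (T) and contain $\Finf$. What the proof uses is the position of their amenable subgroups. Call a subgroup $A\leq G$ \emph{self-linked} if for every $g\in G$ there are infinite subgroups $C\leq A$ and $C'\leq g\inv Ag$ that together generate an amenable group. For free actions, this condition alone is enough.

\begin{introthm}\label{thm:free}
If a countable group has a self-linked amenable subgroup, then all of its free minimal actions on the Cantor space have dynamical comparison. This applies to:
\begin{enumerate}
\item irreducible non-uniform lattices in connected centre-free semisimple Lie groups without compact factors and of real rank at least two;
\item groups with an infinite amenable normal, or commensurated, subgroup;
\item products of two groups that both contain an infinite amenable subgroup;
\item $\SL_n(R)$ and $\GL_n(R)$, for $n\geq3$ and $R$ a countably infinite integral domain;
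\item Thompson's groups $F$, $T$ and $V$, and countable weakly branch groups.
\end{enumerate}
\end{introthm}

For instance, all free minimal Cantor actions of $\Finf\times\Z$ and of $\mathbb F_2\times\mathbb F_2$ have comparison. Freeness cannot simply be dropped here, since $\Finf\times\Z$ can act through the examples of \cite{BP}.

The proofs take place in the type semigroup $S(G\ltimes X)$ and have three steps. The main difficulty is that a clopen set may miss entire orbits of the amenable subgroup $A$, so that comparison for $A$ cannot be applied to it. We first show that every nonempty clopen set can be rearranged by $G$ so as to meet every $A$-orbit. This is done by repeated halving, which reduces the problem to conflicts involving one conjugate of $A$ at a time. Each conflict is then resolved inside an amenable group $\langle C,C'\rangle$. Secondly, we show that a set with many disjoint copies in $X$ is dominated by one that is small for all $A$-invariant measures. Together, these two steps give Theorem~\ref{thm:free}. For Theorem~\ref{thm:arithmetic}, the third step shows that the points where the argument breaks down are fixed by horospherical lattices, and that such fixed sets are negligible in the type semigroup.

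The essential input is the work of Glasner and Liu \cite{GL}. We use their theorems for non-minimal actions of subgroups, and we follow them in reaching comparison through weak comparability. The third step relies on the arithmeticity theorem of Benoist and Miquel \cite{BM}. Passing a property from a subgroup to the whole group through commutation or weak normality is an idea familiar from cost \cite{Gab} and $\ell^2$-Betti numbers \cite{PT}. For amenable groups, Naryshkin \cite{Nar} passed almost finiteness from a normal subgroup to the whole group.

The analogy with cost can be made quantitative. Write $c(G)$ for the cost of the Bernoulli shift of $G$.

\begin{introthm}\label{thm:cost}
Let an infinite finitely generated group $G$ act freely on the Cantor space $X$. If $a,b\in C(X,\N)$ satisfy
\[
\mu(a)+c(G)-1<\mu(b)
\]
for every invariant probability measure $\mu$, then $[a]+z\leq[b]+z$ for some $z\in S(G\ltimes X)$. In particular, if $G$ has fixed price one, then a free minimal Cantor action with an invariant probability measure has dynamical comparison if and only if its type semigroup is cancellative.
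\end{introthm}

The measure-preserving counterexamples of \cite{BP} have cancellative type semigroups. Theorem~\ref{thm:cost} excludes this behaviour for free actions of all higher rank lattices, uniform or not, and of all products of two infinite finitely generated groups, since these have fixed price one \cite{FMW,Khe}. We do not know whether Theorem~\ref{thm:free} extends to all of these groups, so Question~\ref{qst} is not settled in full.

\section{Preliminaries}

This section fixes notation, states the comparison theorems that we use, and introduces a class of negligible closed sets.

\begin{nota}
Throughout, $G$ is a countably infinite group acting on the Cantor space $X$, and $\N=\{0,1,2,\dots\}$. For a function $a$ on $X$ we put $(g\cdot a)(x)=a(g\inv x)$ and $\mu(a)=\int a\,d\mu$. For a subgroup $H\leq G$, the compact set of $H$-invariant Borel probability measures is denoted by $M_H(X)$. We write $\Fix(H)$ for the set of points fixed by $H$, and
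\[
\Per_N(H)=\{x\in X\colon |Hx|<N\}.
\]
Both sets are closed. Unless stated otherwise, functions belong to $C(X,\N)$.
\end{nota}

\subsection{Type semigroups}

Let $H\leq G$. We write $a\sim_Hb$ if $a=\sum_{h\in H}a_h$ and $b=\sum_{h\in H}h\cdot a_h$ for some functions $a_h$, only finitely many of which are nonzero. We write $a\sub_Hb$ if $a\sim_Hb'$ for some $b'\leq b$. Both relations are transitive and compatible with addition. The \emph{type semigroup} $S(H\ltimes X)$ is $C(X,\N)/{\sim_H}$, and $\sub_H$ induces its algebraic preorder.

It is sometimes convenient to replace $a$ by the compact open set
\[
\Sigma(a)=\{(x,j)\in X\times\N\colon j<a(x)\}.
\]
Then $a\sub_Hb$ holds exactly when there is an injective \emph{piecewise translation} $\Sigma(a)\to\Sigma(b)$. By this we mean a map that has the form $(x,j)\mapsto(hx,j')$, with fixed $h\in H$ and $j'\in\N$, on each of finitely many clopen pieces.

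\begin{lem}\label{lem:basic}
Suppose that $G\acts X$ is minimal. Let $v\neq0$ and $m\geq1$. Then $1_X\sub_Gnv$ for some $n$, and $m1_U\sub_Gv$ for some nonempty clopen set $U$.
\end{lem}
\begin{proof}
Finitely many translates of the support of $v$ cover $X$, which gives the first claim. Since $X$ has no isolated points, any point has $m$ distinct translates in the support of $v$. Take for $U$ a sufficiently small neighbourhood of such a point.
\end{proof}

\subsection{Dynamical comparison}

For minimal actions, it suffices to compare very small elements with a given one.

\begin{thm}[{\cite[Propositions 2.18 and 2.20]{Mel}}]\label{thm:Mel}
For a minimal action $G\acts X$, the following are equivalent:
\begin{enumerate}
\item the action has dynamical comparison;
\item $S(G\ltimes X)$ is almost unperforated;
\item for every $v\neq0$ there is $k\geq1$ such that $kd\sub_G1_X$ implies $d\sub_Gv$.
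\end{enumerate}
If they hold and $M_G(X)\neq\emptyset$, then $S(G\ltimes X)$ is cancellative.
\end{thm}

Condition (3) is called \emph{weak comparability}. The next theorem assumes neither minimality nor freeness, which is crucial for us.

\begin{thm}[{Glasner--Liu \cite[Theorems A(i) and B]{GL}}]\label{thm:GL}
Let a countably infinite amenable group $B$ act on $X$, and let $a,b\in C(X,\N)$.
\begin{enumerate}
\item If $\mu(a)<\mu(b)$ for all $\mu\in M_B(X)$, then $a\sub_Bb$.
\item If $3a\sub_B2b$, then $a\sub_Bb$.
\end{enumerate}
\end{thm}

Since $m\leq2^m$, applying (2) $m$ times shows that for such a group $B$,
\begin{equation}\label{eq:iterate}
3^ma\sub_Bmb\quad\Longrightarrow\quad a\sub_Bb.
\end{equation}

\subsection{Thin sets}

In this subsection the action is minimal. The following is a clopen version of the notion of thinness in \cite{Buck}.

\begin{defn}
A closed set $Z\subseteq X$ is \emph{thin} if for every $v\neq0$ there is a clopen set $W\supseteq Z$ with $1_W\sub_Gv$.
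\end{defn}

The empty set is thin, and so are translates and closed subsets of thin sets. By Lemma~\ref{lem:basic}, finite unions of thin sets are thin. We will verify thinness by induction, using the following general position argument.

\begin{lem}\label{lem:thin}
Let $Z\subseteq X$ be closed and let $D\leq G$ be a finite subgroup. Suppose that for every finite set $F\subseteq G\setminus D$ there is $g\in G$ such that $Z\cap g\inv fgZ$ is thin for all $f\in F$. Then $Z$ is thin.
\end{lem}
\begin{proof}
Given $v\neq0$, choose a nonempty clopen set $U$ with $(|D|+1)1_U\sub_Gv$, and a finite set $K\subseteq G$ with $K\inv U=X$. Apply the hypothesis to $F=K\inv K\setminus D$ and put $Z'=gZ$. The set $\bigcup_{f\in F}(Z'\cap fZ')$ is thin, so it lies in a clopen set $W$ with $1_W\sub_G1_U$.

The compact set $Z'\setminus W$ is disjoint from its translates by elements of $F$. It therefore has a clopen neighbourhood $W'$ with the same property. Choose a clopen partition $W'=\bigsqcup_{k\in K}W_k$ with $kW_k\subseteq U$. If $kW_k$ meets $k'W_{k'}$, then $W'$ meets $k\inv k'W'$, and so $k\inv k'\in D$. Hence each point lies in at most $|D|$ of the sets $kW_k$, which gives $1_{W'}\sub_G|D|1_U$. The clopen set $g\inv(W\cup W')$ contains $Z$, and its indicator function is $\sub_Gv$.
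\end{proof}

\section{Linked subgroups}\label{sec:links}

We now introduce the group-theoretic hypothesis and verify it for the groups in Theorem~\ref{thm:free}(2)--(5). Lattices are treated in Section~\ref{sec:arithmetic}.

\begin{defn}
A \emph{link} between subgroups $A$ and $A'$ of $G$ is a pair $(C,C')$ of infinite subgroups $C\leq A$ and $C'\leq A'$ such that $\langle C,C'\rangle$ is amenable. Thus $A$ is self-linked when there is a link between $A$ and $g\inv Ag$ for every $g\in G$.
\end{defn}

\begin{ex}
Let $A$ be amenable, and suppose that $A\cap g\inv Ag$ is infinite for all $g\in G$. Taking both $C$ and $C'$ to be this intersection shows that $A$ is self-linked. This covers infinite amenable subgroups that are normal or commensurated, and hence braid groups and Baumslag--Solitar groups.
\end{ex}

\begin{ex}
Let $G=G_1\times G_2$, and let $A_i\leq G_i$ be infinite and amenable. Then $A_1\times A_2$ is self-linked, because $A_1$ commutes with $g\inv A_2g\leq G_2$.
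\end{ex}

\begin{ex}
Let $G$ be $\SL_n(R)$ or $\GL_n(R)$, where $n\geq3$ and $R$ is a countably infinite integral domain. For a column vector $v$, let $A_v$ be the abelian group of matrices $1+v\phi$, where $\phi$ is a row vector with $\phi v=0$. Put $A=A_{e_1}$, so that $g\inv Ag=A_v$ with $v=g\inv e_1$. The group
\[
C=\{1+e_1\phi\colon\phi e_1=\phi v=0\}\leq A
\]
is infinite because $n\geq3$. It fixes $v$ and therefore normalises $A_v$. So $\langle C,A_v\rangle$ is metabelian, and $(C,A_v)$ is a link.
\end{ex}

\begin{ex}
Let $G$ act faithfully on a nonempty metrisable space without isolated points, so that every nonempty open set supports a nontrivial element. This is the case for Thompson's groups and for weakly branch groups. Fix points $p_1\neq p_2$. Choose nontrivial elements $g_{i,n}$, for $i=1,2$ and $n\in\N$, with pairwise disjoint supports that shrink to $p_i$ as $n\to\infty$. They generate an abelian group $A$. Given $g\in G$, choose $i$ with $p_i\neq g\inv p_1$. For large $n_0$, the infinite groups
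\[
\langle g_{i,n}\colon n\geq n_0\rangle\quad\text{and}\quad g\inv\langle g_{1,n}\colon n\geq n_0\rangle g
\]
have disjoint supports, so they commute and form a link.
\end{ex}

\begin{rmk}
A non-abelian free group has no self-linked amenable subgroup. Its amenable subgroups are cyclic, two of them are linked only if they are commensurable, and maximal cyclic subgroups are malnormal.
\end{rmk}

\section{Actions with dynamical comparison}\label{sec:criterion}

In this section we prove the criterion behind both Theorem~\ref{thm:arithmetic} and Theorem~\ref{thm:free}. Informally, it asks that outside a thin set, some link has long orbits on both of its sides.

\begin{thm}\label{thm:criterion}
Let $G\acts X$ be minimal and let $A\leq G$ be amenable. Suppose that for every $g\in G$ there is a nonempty finite set $\mathcal L_g$ of links between $A$ and $g\inv Ag$ such that
\[
Z_{g,N}=\bigcap_{(C,C')\in\mathcal L_g}\bigl(\Per_N(C)\cup\Per_N(C')\bigr)
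\]
is thin for every $N\geq1$. Then $G\acts X$ has dynamical comparison.
\end{thm}

\subsection{Division with a small remainder}

Along long orbits of a subgroup, a function can be divided by $k$ almost exactly.

\begin{lem}\label{lem:division}
Let $C\leq G$ and $k,N\geq1$, and suppose that $a$ vanishes on $\Per_N(C)$. Then there are $q,r\in C(X,\N)$ such that $a\sim_Ckq+r$ and $\mu(r)<k/N$ for all $\mu\in M_C(X)$.
\end{lem}
\begin{proof}
Call a \emph{pattern} a clopen set $W$ together with pairs $(c_1,j_1),\dots,(c_k,j_k)$ in $C\times\N$ such that the sets $c_iW\times\{j_i\}$ are pairwise disjoint. There are countably many patterns, and we enumerate them. Put $E_0=\Sigma(a)$. Using the $n$-th pattern, define
\[
W_n=\{x\in W\colon(c_ix,j_i)\in E_{n-1}\text{ for all }i\},\qquad
E_n=E_{n-1}\setminus\bigcup_{i=1}^kc_iW_n\times\{j_i\}.
\]
Let $r_n(x)$ be the number of points of $E_n$ above $x$, and let $q_n=\sum_{l\leq n}1_{W_l}$. These functions are continuous, and $a\sim_Ckq_n+r_n$.

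Any $k$ distinct points of $X\times\N$ above a single $C$-orbit can be written as $(c_ix,j_i)$ for some pattern and some $x\in W$. They cannot all survive the step that uses this pattern. Hence $r_\infty=\inf_nr_n$ has sum at most $k-1$ over each $C$-orbit.

Let each $x\notin\Per_N(C)$ choose $N$ distinct points of its orbit in a Borel way, and send mass $r_\infty(x)$ to each of them. Every point receives mass at most $k-1$, and $r_\infty$ vanishes on $\Per_N(C)$. For $\mu\in M_C(X)$ the mass sent and the mass received have the same integral, so $N\mu(r_\infty)\leq k-1$. The open sets $\{\mu\colon\mu(r_n)<k/N\}$ therefore increase to the compact set $M_C(X)$, and one of them is all of it.
\end{proof}

\begin{nota}
From here until the end of the proof of Theorem~\ref{thm:criterion}, we assume its hypotheses. Note that $A$ is infinite and that $M_A(X)$ is nonempty.
\end{nota}

If $\mu\in M_A(X)$ and $g\in G$, then the measure $a\mapsto\mu(g\cdot a)$ is invariant under $g\inv Ag$. So a link between $A$ and $g\inv Ag$ gives two ways of dividing a function $b$: one controlled by $\mu(b)$, and one controlled by $\mu(g\cdot b)$.

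\begin{lem}\label{lem:split}
Let $(a_g)_{g\in F}$ be a family of functions indexed by a finite set $F\subseteq G$. Let $k,k'\geq1$, $\varepsilon>0$ and $w\neq0$. Then there are a finite set $I$, elements $g_i\in F$ and links $(C_i,C_i')$ between $A$ and $g_i\inv Ag_i$ for $i\in I$, and functions $t_g,b_i,q_i,r_i,q_i',r_i'$ such that:
\begin{enumerate}
\item $a_g=t_g+\sum_{i\colon g_i=g}b_i$ for $g\in F$, and $\sum_gt_g\sub_Gw$;
\item $b_i\sim_{C_i}kq_i+r_i$ and $b_i\sim_{C_i'}k'q_i'+r_i'$;
\item for every $\mu\in M_A(X)$,
\[
\mu(b_i)=k\mu(q_i)+\mu(r_i),\qquad\mu(g_i\cdot b_i)=k'\mu(g_i\cdot q_i')+\mu(g_i\cdot r_i'),
\]
and $\sum_i\mu(r_i+g_i\cdot r_i')<\varepsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $I$ index the disjoint union of the sets $\mathcal L_g$ for $g\in F$, and choose $N>|I|(k+k')/\varepsilon$. By Lemma~\ref{lem:basic} there is a nonempty clopen set $U$ with $(\sum_g\max a_g)1_U\sub_Gw$. Choose clopen sets $W_g\supseteq Z_{g,N}$ with $1_{W_g}\sub_G1_U$, and put $t_g=a_g1_{W_g}$. Then $\sum_gt_g\sub_Gw$.

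The compact set $X\setminus W_g$ is covered by the open sets $X\setminus(\Per_N(C_i)\cup\Per_N(C_i'))$ with $g_i=g$. Choose a clopen partition subordinate to this cover, and let the $b_i$ be the restrictions of $a_g$ to its parts. This gives (1). Applying Lemma~\ref{lem:division} to $b_i$, once with $C_i$ and once with $C_i'$, gives (2).

Let $\mu\in M_A(X)$. Then $\mu$ is $C_i$-invariant and $a\mapsto\mu(g_i\cdot a)$ is $C_i'$-invariant. This yields the two identities in (3), as well as $\mu(r_i)<k/N$ and $\mu(g_i\cdot r_i')<k'/N$. The last inequality follows from the choice of $N$.
\end{proof}

\subsection{Spreading a clopen set over all orbits of \texorpdfstring{$A$}{A}}

Call a function $v$ \emph{large} if there is $y\sub_Gv$ such that $\mu(y)>0$ for all $\mu\in M_A(X)$. The next lemma is the heart of the argument.

\begin{lem}\label{lem:halving}
If $2v$ is large and $w\neq0$, then $v+w$ is large.
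\end{lem}
\begin{proof}
Choose $y\sub_G2v$ and, by compactness, $\delta>0$ such that $\mu(y)\geq\delta$ for all $\mu\in M_A(X)$. We first claim that there are a finite set $F\subseteq G$ and functions $p$ and $a_g$ with
\begin{equation}\label{eq:conflicts}
y=p+\sum_{g\in F}(a_g+g\cdot a_g)\qquad\text{and}\qquad p+\sum_{g\in F}a_g\sub_Gv.
\end{equation}
Indeed, there are a clopen partition $\Sigma(y)=Y_1\sqcup Y_2$ and injective piecewise translations $\phi_j\colon Y_j\to\Sigma(v)$. Let $E=\phi_1\inv(\phi_2Y_2)$ and $\theta=\phi_2\inv\phi_1\colon E\to Y_2$. Together, $\phi_1$ and $\phi_2$ define an injective map on $\Sigma(y)\setminus\theta E$. Partition $E$ into clopen sets $E_g$ on which $\theta$ acts by $g$ in the first coordinate. Let $a_g(x)$ and $p(x)$ count the points above $x$ in $E_g$ and in $\Sigma(y)\setminus(E\cup\theta E)$, respectively. Then \eqref{eq:conflicts} holds.

Apply Lemma~\ref{lem:split} to $(a_g)$ and $w$, with $k=k'=3$ and $\varepsilon=\delta$. Put $B_i=\langle C_i,C_i'\rangle$. Both $3q_i$ and $3q_i'$ are $\sub_{B_i}b_i$, so $3(q_i+q_i')\sub_{B_i}2b_i$. Since $B_i$ is amenable, Theorem~\ref{thm:GL}(2) gives
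\[
q_i+q_i'\sub_{B_i}b_i.
\]
Now define
\[
y'=p+\sum_{g\in F}(t_g+g\cdot t_g)+\sum_{i\in I}(q_i+g_i\cdot q_i').
\]
On the one hand,
\[
y'\sub_Gp+2\sum_gt_g+\sum_ib_i=\Bigl(p+\sum_ga_g\Bigr)+\sum_gt_g\sub_Gv+w.
\]
On the other hand, for $\mu\in M_A(X)$, Lemma~\ref{lem:split}(3) and \eqref{eq:conflicts} give
\[
3\mu(y')\geq\mu(y)-\sum_i\mu(r_i+g_i\cdot r_i')>0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:large}
Every nonzero $v\in C(X,\N)$ is large.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:basic}, we may successively choose a nonempty clopen set $U$ with $2\cdot1_U\sub_Gv$, an integer $n\geq1$ with $1_X\sub_G2^n1_U$, and $w\neq0$ with $nw\sub_G1_U$. We show by induction on $j=0,\dots,n$ that $2^{n-j}1_U+jw$ is large. For $j=0$, take $y=1_X$. If the claim holds for some $j<n$, then $2(2^{n-j-1}1_U+jw)$ is large as well, and Lemma~\ref{lem:halving} gives the claim for $j+1$. Finally, $1_U+nw\sub_Gv$.
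\end{proof}

\subsection{Small elements}

An element with many disjoint copies in $X$ need not be small for $A$-invariant measures. We show that it is nevertheless dominated by one that is.

\begin{prop}\label{prop:small}
For every $\delta>0$ there is $k\geq1$ with the following property. Whenever $kd\sub_G1_X$ and $w\neq0$, there is $d'$ such that $d\sub_Gd'+w$ and $\mu(d')<\delta$ for all $\mu\in M_A(X)$.
\end{prop}
\begin{proof}
Choose an integer $m>2/\delta$, and put $n=3^m$ and $k=3^n$. Suppose that $kd\sub_G1_X$, and write $kd=\sum_{g\in F}a_g$ with $\sum_gg\cdot a_g\leq1_X$. Apply Lemma~\ref{lem:split} to $(a_g)$ and $w$, with the pair of divisors $(n,m)$ and with $\varepsilon=\delta/2$. Put $t=\sum_gt_g$. Since every $C_i$ lies in $A$,
\[
3^nd=t+\sum_ib_i\sim_At+\sum_i(nq_i+r_i)\leq n\Bigl(t+\sum_i(q_i+r_i)\Bigr).
\]
By \eqref{eq:iterate} for the group $A$, we get $d\sub_At+\sum_i(q_i+r_i)$. Next, with $B_i=\langle C_i,C_i'\rangle$, we have
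\[
3^mq_i\sub_{B_i}b_i\sub_{B_i}m(q_i'+r_i').
\]
By \eqref{eq:iterate} for the group $B_i$, we get $q_i\sub_{B_i}q_i'+r_i'$. It follows that $d\sub_Gd'+w$, where
\[
d'=\sum_i(g_i\cdot q_i'+r_i+g_i\cdot r_i').
\]
For $\mu\in M_A(X)$, Lemma~\ref{lem:split}(3) gives
\[
\mu(d')<\frac1m\sum_i\mu(g_i\cdot b_i)+\frac\delta2\leq\frac1m+\frac\delta2<\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We verify weak comparability. Let $v\neq0$, and choose a nonempty clopen set $U$ with $2\cdot1_U\sub_Gv$. By Proposition~\ref{prop:large} and compactness, there are $y\sub_G1_U$ and $\delta>0$ with $\mu(y)\geq\delta$ for all $\mu\in M_A(X)$. Let $k$ be given by Proposition~\ref{prop:small}.

If $kd\sub_G1_X$, then $d\sub_Gd'+1_U$ for some $d'$ with $\mu(d')<\mu(y)$ for all $\mu\in M_A(X)$. Theorem~\ref{thm:GL}(1) gives $d'\sub_Ay$, and so $d\sub_Gy+1_U\sub_Gv$. The conclusion follows from Theorem~\ref{thm:Mel}.
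\end{proof}

\begin{cor}\label{cor:free}
A minimal action $G\acts X$ has dynamical comparison in each of the following cases:
\begin{enumerate}
\item the action is free, and $G$ has a self-linked amenable subgroup;
\item the action is topologically free, and $G$ has an infinite amenable normal subgroup.
\end{enumerate}
\end{cor}
\begin{proof}
In case (1), let $\mathcal L_g$ consist of any one link. Infinite subgroups have infinite orbits, so $Z_{g,N}$ is empty. In case (2), let $A$ be the normal subgroup and let $\mathcal L_g=\{(A,A)\}$. The closed set $\Per_N(A)$ is $G$-invariant. By the Baire category theorem, some point has trivial stabiliser, and this point is not in $\Per_N(A)$. By minimality, $\Per_N(A)$ is empty.
\end{proof}

Together with Section~\ref{sec:links}, this proves all of Theorem~\ref{thm:free} except item (1).

\section{Arithmetic groups}\label{sec:arithmetic}

In this section we find links in arithmetic groups and show that their exceptional sets are thin. We use the standard structure theory of isotropic groups \cite[\S\S20--21]{Borel} and of arithmetic subgroups \cite[Chapter 4]{PR}.

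\begin{nota}
Let $\alg G$ be a connected almost $\Q$-simple group with $\Q$-rank at least one and $\R$-rank at least two. Let $\Gamma\leq\alg G(\Q)$ be arithmetic. It is a Zariski dense lattice in $\alg G(\R)$. Fix a minimal parabolic $\Q$-subgroup $\alg P$ with unipotent radical $\alg U$.
\end{nota}

If $\alg V\leq\alg G$ is a nontrivial unipotent $\Q$-subgroup, then $\Gamma\cap\alg V$ is an infinite finitely generated nilpotent group and a lattice in $\alg V(\R)$. A subgroup of it has finite index if and only if it is Zariski dense in $\alg V$ \cite[Chapter II]{Rag}.

\subsection{Links}

Let $g\in\Gamma$, and put $\alg P'=g\inv\alg Pg$ and $\alg U'=g\inv\alg Ug$. The intersection $\alg P\cap\alg P'$ contains the centraliser of a maximal $\Q$-split torus $\alg S$. Let $\Phi$ be the set of indivisible roots of $\alg S$. Let $\Psi,\Psi'\subseteq\Phi$ be the positive systems defined by $\alg P$ and $\alg P'$. For $\alpha\in\Phi$, let $\alg U_\alpha$ be the unipotent $\Q$-group with Lie algebra $\mathfrak g_\alpha+\mathfrak g_{2\alpha}$, and put $\Gamma_\alpha=\Gamma\cap\alg U_\alpha$.

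\begin{prop}\label{prop:lattice}
The group $\Gamma$ has a self-linked solvable subgroup. If the $\Q$-rank is at least two, then
\begin{equation}\label{eq:links}
\mathcal L_g=\{(\Gamma_\alpha,\Gamma_\beta)\colon\alpha\in\Psi,\ \beta\in\Psi',\ \beta\neq-\alpha\}
\end{equation}
is a nonempty finite set of links between $A=\Gamma\cap\alg U$ and $g\inv Ag$.
\end{prop}
\begin{proof}
Suppose first that the $\Q$-rank is at least two. Then $\Psi$ has at least two elements, so $\mathcal L_g$ is nonempty. Two indivisible roots $\alpha$ and $\beta\neq-\alpha$ lie in a common positive system. Hence $\Gamma_\alpha$ and $\Gamma_\beta$ generate a nilpotent group. They are contained in $A$ and in $g\inv Ag=\Gamma\cap\alg U'$, respectively.

Suppose now that the $\Q$-rank is one. Fix a Levi $\Q$-subgroup $\alg L$ of $\alg P$. It is the almost direct product of a one-dimensional split torus and a $\Q$-anisotropic reductive group $\alg M$. Since $\alg L$ has the same $\R$-rank as $\alg G$, the group $\alg M(\R)$ is not compact. Its cocompact lattice $\Gamma\cap\alg M$ is therefore an infinite finitely generated linear group, and so contains an element $t$ of infinite order. Let $A$ be the solvable group $\langle t\rangle(\Gamma\cap\alg U)$.

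The centraliser of $\alg S$ is another Levi $\Q$-subgroup of $\alg P$, so it equals $u\alg Lu\inv$ for some $u\in\alg U(\Q)$. Thus $\ell=utu\inv$ lies in $\alg P'$. Since $u$ commensurates $\Gamma$, we have $\ell^k\in\Gamma$ for some $k\geq1$. Then $\ell^kt^{-k}\in\Gamma\cap\alg U$, and so $\ell^k\in A$. The infinite cyclic group $\langle\ell^k\rangle$ normalises $\Gamma\cap\alg U'\leq g\inv Ag$, so these two groups form a link.
\end{proof}

By the arithmeticity theorem of Margulis \cite[Chapter IX]{Mar}, every lattice in Theorem~\ref{thm:free}(1) is isomorphic to a group $\Gamma$ as above. This completes the proof of Theorem~\ref{thm:free}.

\subsection{Fixed points of horospherical lattices}

A \emph{horospherical} subgroup is the unipotent radical of a proper parabolic subgroup. We need the following theorem, which extends earlier work of Venkataramana and Oh.

\begin{thm}[{Benoist--Miquel \cite[Theorem 1.1]{BM}}]\label{thm:BM}
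In a semisimple real algebraic group of real rank at least two, a discrete Zariski dense subgroup that contains an irreducible lattice of a nontrivial horospherical subgroup is a lattice.
\end{thm}

Here irreducible means that the intersection with every proper normal algebraic subgroup is finite. This is automatic for subgroups of $\alg G(\Q)$. Indeed, a rational point of a proper normal subgroup lies in all its Galois conjugates, and is therefore central.

\begin{prop}\label{prop:horo}
Let $\Gamma\acts X$ be minimal. Let $\alg V$ be the unipotent radical of a proper parabolic $\Q$-subgroup, and let $\Delta$ have finite index in $\Gamma\cap\alg V$. Then $\Fix(\Delta)$ is thin.
\end{prop}
\begin{proof}
Consider the groups $\Lambda$ with $\Delta\leq\Lambda\leq\Gamma$ whose Zariski closure $\alg H$ is connected. The group $\Delta$ is one of them. We show by descending induction on $\dim\alg H$ that $Z=\Fix(\Lambda)$ is thin.

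If $\alg H=\alg G$, then $\Lambda$ is a lattice by Theorem~\ref{thm:BM}, so it has finite index in $\Gamma$. All $\Gamma$-orbits in $X$ are infinite, and hence $Z$ is empty.

Otherwise, $\alg H$ is a connected $\Q$-subgroup that is neither trivial nor all of $\alg G$. Its normaliser $\alg N$ is then a proper $\Q$-subgroup. The intersection of all conjugates of $\alg N$ is a proper normal $\Q$-subgroup, so it is central. Let $D$ be the intersection of $\Gamma$ with the finite centre of $\alg G$. For each $f\in\Gamma\setminus D$, the set
\[
\{g\in\alg G\colon g\inv fg\in\alg N\}
\]
is therefore a proper Zariski closed subset of $\alg G$.

Let $F\subseteq\Gamma\setminus D$ be finite. Since $\alg G$ is irreducible and $\Gamma$ is Zariski dense, there is $g\in\Gamma$ such that $h=g\inv fg$ lies outside $\alg N$ for every $f\in F$. For each such $h$ we have
\[
Z\cap hZ=\Fix\bigl(\langle\Lambda,h\Lambda h\inv\rangle\bigr).
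\]
The Zariski closure of the group on the right is generated by $\alg H$ and $h\alg Hh\inv\neq\alg H$. It is connected and has larger dimension than $\alg H$. By induction, $Z\cap hZ$ is thin. Lemma~\ref{lem:thin} now shows that $Z$ is thin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arithmetic}]
We apply Theorem~\ref{thm:criterion} with $A=\Gamma\cap\alg U$ and the links \eqref{eq:links}. Fix $g$ and $N$. For $\beta\in\Phi$, let $\Gamma_\beta^N$ be the intersection of all subgroups of index at most $N$ in $\Gamma_\beta$. It has finite index, because $\Gamma_\beta$ is finitely generated, and it fixes every point of $\Per_N(\Gamma_\beta)$. For $\Theta\in\{\Psi,\Psi'\}$ and $\alpha\in\Theta$, put
\[
\Delta_{\Theta,\alpha}=\langle\Gamma_\beta^N\colon\beta\in\Theta\setminus\{\alpha\}\rangle.
\]

Let $x\in Z_{g,N}$, and let $\Xi=\{\beta\in\Phi\colon x\notin\Per_N(\Gamma_\beta)\}$. If $\Xi$ contained one root of $\Psi'$ and two roots of $\Psi$, then one of the latter would not be opposite to the former. This would contradict $x\in Z_{g,N}$. So $\Xi$ meets one of $\Psi$ and $\Psi'$ in at most one root. It follows that $Z_{g,N}$ is contained in the finite union of the sets $\Fix(\Delta_{\Theta,\alpha})$.

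The Zariski closure $\alg V$ of $\Delta_{\Theta,\alpha}$ is generated by the groups $\alg U_\beta$ with $\beta\in\Theta\setminus\{\alpha\}$. If $\alpha$ is a simple root of $\Theta$, then $\alg V$ is the unipotent radical of the standard parabolic $\Q$-subgroup attached to $\{\alpha\}$. This parabolic subgroup is proper because the $\Q$-rank is at least two. If $\alpha$ is not simple, then $\alg V$ contains all simple root groups. In characteristic zero these generate the unipotent radical of the minimal parabolic subgroup, so $\alg V$ is that radical.

In both cases $\Delta_{\Theta,\alpha}$ has finite index in $\Gamma\cap\alg V$, and its fixed set is thin by Proposition~\ref{prop:horo}. Hence $Z_{g,N}$ is thin.
\end{proof}

\begin{rmk}
The actions in Theorems~\ref{thm:arithmetic} and~\ref{thm:free} satisfy a clopen form of Tarski's alternative. Either there is an invariant probability measure, and then the type semigroup is cancellative and almost unperforated by Theorem~\ref{thm:Mel}, or every nonempty clopen set is paradoxical. By \cite[Corollary E]{Li}, their transformation groupoids also satisfy Matui's AH conjecture.
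\end{rmk}

\section{Cost and perforation}

This last section proves Theorem~\ref{thm:cost} and does not use linked subgroups. The idea is to round a real flow to an integral one, losing at most one unit on each edge outside a spanning forest. On a finite graph, this is the fact that a divisor of degree at least the genus is equivalent to an effective one \cite{BN}.

Let $G$ be infinite, with a finite generating set $S$. A \emph{graphing} of an action is a countable family $(g_i,U_i)_i$ of group elements and Borel sets. It defines a graph with an edge from $x$ to $g_ix$, labelled $i$, for each $x\in U_i$. Let $\Omega=\{0,1\}^G$, with the shift $(h\xi)(g)=\xi(gh)$ and the uniform product measure $\lambda$. Then $c(G)$ is the infimum of $\sum_i\lambda(U_i)$ over graphings that connect almost every orbit in $\Omega$.

Ab\'ert and Weiss \cite{AW} proved that no free probability-measure-preserving action of $G$ has cost larger than $c(G)$. In particular, $c(G)=1$ exactly when $G$ has fixed price one. We need a version of their bound that is continuous and holds for all invariant measures at once. It follows from the classical method of conditional expectations.

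\begin{lem}\label{lem:graphing}
Let $G\acts X$ be free and let $\gamma>c(G)$. Then there is a finite graphing $(g_i,U_i)_i$ with clopen $U_i$ that connects every orbit and satisfies $\sum_i\mu(U_i)<\gamma$ for all $\mu\in M_G(X)$.
\end{lem}
\begin{proof}
Take a graphing of $\Omega$ of total measure less than $\gamma$ that connects almost every orbit. Say that a graphing \emph{covers} $(s,\xi)\in S\times\Omega$ within $L$ steps if it has a path of length at most $L$ from $\xi$ along which the group elements multiply to $s$. The shift is essentially free. So, for large $L$, a finite subfamily covers all $(s,\xi)$ within $L$ steps, except for $\xi$ in a set of arbitrarily small measure. This remains true after approximating its sets closely enough by clopen ones. For each $s\in S$, add the pair consisting of $s$ and the clopen set of those $\xi$ for which $(s,\xi)$ is not covered within $L$ steps. We obtain a finite clopen graphing $(g_i,\Omega_i)_i$ that covers every $(s,\xi)$ and such that $\psi=\sum_i1_{\Omega_i}$ satisfies $\lambda(\psi)<\gamma$.

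A continuous map $\omega\colon X\to\{0,1\}$ defines an equivariant map $\pi\colon X\to\Omega$ by $\pi(x)(g)=\omega(gx)$. The graphing $(g_i,\pi\inv\Omega_i)_i$ then connects every orbit. It remains to choose $\omega$ so that $\mu(\psi\circ\pi)\leq\lambda(\psi)$ for all $\mu\in M_G(X)$.

The function $\psi$ depends only on the coordinates in a finite set $K\subseteq G$. Let $P\colon[0,1]^K\to\R$ be its extension that is affine in each variable. By freeness, there is a clopen partition $X=X_1\sqcup\dots\sqcup X_m$ such that, for every $x$, the points $kx$ with $k\in K$ lie in different parts. For $\omega\colon X\to[0,1]$, write $\hat\omega(x)=(\omega(kx))_{k\in K}$.

Start from the constant function $\omega_0=\frac12$, for which $P\circ\hat\omega_0=\lambda(\psi)$. Given $\omega_{j-1}$, put
\[
h_j(y)=\sum_{k\in K}(\partial_kP)\bigl(\hat\omega_{j-1}(k\inv y)\bigr).
\]
Define $\omega_j$ to agree with $\omega_{j-1}$ outside $X_j$. On $X_j$, let it be $0$ where $h_j>0$ and $1$ elsewhere. All these functions are locally constant. For each $x$, at most one coordinate of $\hat\omega_{j-1}(x)$ changes in this step. So for $\mu\in M_G(X)$, invariance gives
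\[
\mu(P\circ\hat\omega_j)-\mu(P\circ\hat\omega_{j-1})=\int_{X_j}\bigl(\omega_j-\tfrac12\bigr)h_j\,d\mu\leq0.
\]
Thus $\omega=\omega_m$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cost}]
By compactness, there are $\gamma>c(G)$ and $L\geq1$ with $\mu(b)-\mu(a)>\gamma-1+1/L$ for all $\mu\in M_G(X)$. Take the graphing from Lemma~\ref{lem:graphing}.

We first choose a spanning forest. Rooted subtrees with $L$ vertices come in finitely many labelled shapes. By freeness, the possible roots of each shape can be split into finitely many clopen sets, within each of which different roots give disjoint trees. Go through these sets in turn, keeping every tree that is disjoint from those already kept. This yields a maximal disjoint clopen family of such trees. Since orbits are infinite, every vertex lies within distance $L$ of the family. Attach each remaining vertex to a neighbour closer to the family, using the first such edge in a fixed order of labels and directions.

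The result is a clopen spanning forest whose trees have bounded size, at least $L$ vertices, and one root each. For $\mu\in M_G(X)$, the roots have measure at most $1/L$, so the forest edges have total measure at least $1-1/L$. Let $\ell(x)$ be the number of edges outside the forest that end at $x$. Then $\mu(\ell)<\gamma-1+1/L$, and hence
\[
\mu(b-a-\ell)>0\qquad\text{for all }\mu\in M_G(X).
\]

By the Hahn--Banach theorem, $b-a-\ell$ dominates a finite sum of functions $f-g\cdot f$ with $f$ real and locally constant. Otherwise, separation from the open cone of strictly positive functions would produce $\mu\in M_G(X)$ with $\mu(b-a-\ell)\leq0$. Each $x$ is joined to $gx$ by a path, whose labels can be chosen locally constant in $x$. We can therefore write this sum as
\[
\partial\phi=\sum_i(\phi_i-g_i\cdot\phi_i),
\]
where each $\phi_i$ is real, locally constant and supported in $U_i$. Regard $\phi_i(x)$ as a flow along the edge from $x$ to $g_ix$, and put $\phi_i'=\lfloor\phi_i\rfloor$.

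Sum $\partial(\phi-\phi')$ over a tree $T$ of the forest. Forest edges contribute zero. Any other edge contributes at least $-1$ if it ends in $T$, and at least $0$ otherwise. Thus
\[
\sum_{x\in T}(b-a-\partial\phi')(x)\geq\sum_{x\in T}\bigl(\ell+\partial(\phi-\phi')\bigr)(x)\geq0.
\]
Moving the values of the integer-valued function $b-a-\partial\phi'$ to the roots shows that
\[
b-a=e+\sum_j(z_j-h_j\cdot z_j)
\]
for some $e\in C(X,\N)$ and finitely many $h_j\in G$ and $z_j\in C(X,\Z)$. After adding constants, we may assume that $z_j\geq0$. Then $z=\sum_j[z_j]$ satisfies $[b]+z=[a]+[e]+z$.

Finally, suppose that $c(G)=1$ and that the action is minimal with an invariant probability measure. If the type semigroup is cancellative, then cancelling $z$ gives comparison. The converse is part of Theorem~\ref{thm:Mel}.
\end{proof}

\end{document}
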